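\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\x}{\mathbf x}
\newcommand{\ba}{\mathbf a}
\newcommand{\bs}{\mathbf s}
\newcommand{\bu}{\mathbf u}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Nm}{Nm}
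\DeclareMathOperator{\Tr}{Tr}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Prime points on split cubic hypersurfaces in eight variables}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11P32; 11D25, 11N36, 14G05}

\begin{document}

\begin{abstract}
Let $C_1$ and $C_2$ be non-singular cubic forms, not necessarily diagonal, each in at least four variables and each vanishing on a rational line. We prove a local--global principle for solutions of $C_1(\x_1)+C_2(\x_2)=N$ at which any given finite collection of linear forms in $\x_1$ or in $\x_2$ takes prime values, provided that the forms are pairwise non-proportional and do not vanish on the lines. For indefinite equations these solutions are Zariski dense, so the saturation number is as small as it can be. The proof passes to arithmetic progressions in which the solutions lie in large orbits of two algebraic tori.
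\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Saturation}
Consider the primitive integer zeros of height at most $B$ of a non-singular form in the range of Birch's theorem \cite{Bir}. El-Baz, Loughran and Sofos \cite{ELS} proved that each coordinate typically has about $\log\log B$ prime factors, with independent Gaussian fluctuations. One motivation for their work was the opposite extreme, Sarnak's saturation problem \cite{BGS}: is there a Zariski dense set of solutions in which every coordinate is prime?

For cubic forms their theorem needs $17$ variables, and for non-diagonal forms the known results on prime solutions need far more. We solve the saturation problem for a large family in eight variables. The simplest case is the following.

\begin{theorem}\label{thm:special}
Let $C_1,C_2$ be non-singular integral cubic forms in four variables. Suppose that each surface $C_i=0$ contains a rational line lying in no coordinate plane, and that $F=C_1(\x_1)+C_2(\x_2)$ has a zero in $(0,\infty)^8$. Let $N\in\Z$ be such that $F=N$ is soluble in $p$-adic units for every prime $p$. Then the points whose eight coordinates are all prime are Zariski dense in the affine hypersurface $F=N$.
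\end{theorem}

The first general theorem on prime solutions is due to Cook and Magyar \cite{CM}. Yamagishi \cite{Yam} reduced the number of variables to an exponential function of the degree, and the bound of Liu and Zhao \cite{LZ} is $9216$ for non-singular cubic forms. See Diao and Yamagishi \cite{DY} for recent progress in degree at least four, and Green \cite{Gre} for quadratic forms. For sums of cubes, where one has exponential sums in a single variable, Hua \cite{Hua} needed nine primes, while Kawada and Zhao \cite{KZ} used seven primes and a product of two primes. There are no such exponential sums in Theorem~\ref{thm:special}. Even for integer zeros, the recent improvement of Birch's theorem by Diao and Wurzinger \cite{DW} needs $13$ variables in degree three, and Hooley's theorem \cite{Hoo} needs nine.

\subsection{Arbitrarily many hyperplanes}
As in \cite{ELS}, it is natural to replace the coordinates by other divisors. We can treat any number of hyperplanes, with no increase in the number of variables.

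A \emph{marked cubic form} is a pair $(C,\Psi)$, where $C$ is a non-singular integral cubic form in $n\ge4$ variables, $\Psi$ is a finite non-empty set of pairwise non-proportional integral linear forms, and the projective hypersurface $C=0$ contains a rational line on which no member of $\Psi$ vanishes identically.

Take two marked cubic forms $(C_1,\Psi_1)$ and $(C_2,\Psi_2)$, in disjoint sets of $n_1$ and $n_2$ variables, and put $F=C_1(\x_1)+C_2(\x_2)$. A \emph{prime point} is an integral point at which every member of $\Psi_1\cup\Psi_2$ is a prime number. A real point is \emph{positive} if all these forms are positive there. An integer $N$ is \emph{admissible} if, for every prime $p$, the equation $F=N$ has a solution over $\Z_p$ at which all these forms are units. Our main result is as follows.

\begin{theorem}\label{thm:main}
Let $U\subset\R^{n_1+n_2}$ be an open set of positive points and let $\xi\in F(U)$. There is $\delta>0$ such that, for all sufficiently large $P$ and every admissible $N$ with $|N-\xi P^3|\le\delta P^3$, the hypersurface $F=N$ has a prime point in $PU$.
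\end{theorem}

\begin{corollary}\label{cor:main}\hfill
\begin{enumerate}
\item If $F>0$ at some positive point, then every sufficiently large admissible integer is the value of $F$ at a prime point.
\item If $F=0$ at some positive point, then for every admissible $N$ the prime points are Zariski dense in $F=N$.
\end{enumerate}
\end{corollary}

Theorem~\ref{thm:special} is part (2) for the coordinate forms. In general, part (2) says that the saturation number of the product of the linear forms equals the number of its factors.

\begin{remark}
Theorem~\ref{thm:main} is an existence theorem. The solutions come from sparse families, and we do not obtain an asymptotic formula. The proof makes essential use of both the splitting of $F$ and the rational lines.
\end{remark}

\begin{remark}
The only deep input is Theorem~\ref{thm:gowers}, on the Gowers uniformity of the primes. It combines two results which we cite from preprints: Leng's bound \cite{Leng}, and the non-existence of Landau--Siegel zeros \cite{OAI}.
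\end{remark}

\subsection{The method}
On a general plane through the line, a marked cubic form becomes
\[
k(ck^2+b\Nm z),
\]
where $z$ lies in a quadratic ring. This is a geometric version of the pairing of cubes used by Linnik \cite{Lin}. Three variables of size $P$ represent an integer of size $P^3$ about once on average, so most integers have no representation by a prime point of the plane. We therefore pass to arithmetic progressions in which the representations come in large clusters.

Suppose first that $z$ is divisible by $\beta_1\cdots\beta_\ell$. Conjugating some of the $\beta_i$ gives $2^\ell$ points with the same value, as in work on lattice points on circles \cite{EH}. These points are linear functions of three free variables. Hence the variance of the number of prime points in a cluster is a problem on linear equations in primes, in the sense of Green and Tao \cite{GT}. If $2^\ell$ exceeds every power of $\log P$, then almost every cluster contains a prime point.

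The integers $m$ represented in this way are too sparse for a binary additive problem. To repair this, we make $m$ divisible by a product of many further factors, and move those factors in and out of $k$. The second variance involves a shift by a quadratic polynomial, and ordinary Fourier analysis controls it. We find that almost every integer in a certain progression, with a prime factor in a certain range near $P$, is a value at a prime point. Two such sets are easily added.

\subsection{Outline of the paper}
In \S\ref{sec:conics} we state and prove our technical result on ternary forms, Theorem~\ref{thm:tech}. In \S\ref{sec:application} we choose the two planes and deduce Theorem~\ref{thm:main} and Corollary~\ref{cor:main}. Two examples are given in \S\ref{sec:examples}.

\subsection{Notation and conventions}
The parameter $P$ tends to infinity, and
\[
\cL=\log P,\quad y=\exp((\log\cL)^2),\quad Y=\exp((\log\cL)^3),\quad w=\exp\big((\log\lfloor P\cL\rfloor)^{1/10}\big).
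\]
We write $A\lesssim B$ for $|A|\ll\cL^{O(1)}B$. A quantity is \emph{small} if its absolute value is at most $\exp((\log\cL)^{O(1)})$. Thus $y$ exceeds every fixed power of $\cL$, and $\exp(\cL^{\gamma})$ exceeds every small quantity for each fixed $\gamma>0$. Implied constants may depend on everything that is fixed as $P\to\infty$.

We write $\E$ for an average, $e(t)=e^{2\pi it}$, and $\tau$ for the divisor function. We put $\vartheta(n)=\log n$ if $n$ is prime and $\vartheta(n)=0$ otherwise. For a non-zero integer $D$, which may be a square, let $\cO_D=\Z[X]/(X^2-D)$, with its conjugation, norm $\Nm$ and trace $\Tr$.

\section{Prime points on a family of conics}\label{sec:conics}

\subsection{The technical theorem}
A \emph{conic datum} consists of the following objects.
\begin{itemize}
\item A ring $\cO=\cO_D$, an integer $r\ge1$, and a finite set $S$ of primes containing those which divide $D$ and all $p\le4r+7$.
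\item A cubic form and $r$ pairwise non-proportional linear forms on $\Z\times\cO$,
\begin{equation}\label{eq:shape}
\Phi(k,z)=k(ck^2+b\Nm z),\qquad \psi_i(k,z)=\alpha_ik+\Tr(\mu_iz),
\end{equation}
where $\alpha_i\in\Q$ is integral outside $S$, while $b,c\in\Q$ and $\mu_i\in\cO\otimes\Q$ are units outside $S$.
\item For each $p\in S$, a point $(k_p,z_p)\in\Z_p^\times\times(\cO\otimes\Z_p)$ with $\Nm z_p\ne0$ and $\Phi(k_p,z_p)\in\Z_p$. We write $k^*,z^*,m^*$ for the tuples $(k_p)$, $(z_p)$, $(\Phi(k_p,z_p))$.
\item A modulus $q_0$ whose set of prime factors is $S$, such that each $\psi_i(k,z)$ is an integer coprime to $q_0$ whenever
\begin{equation}\label{eq:class}
(k,z)\in\Z\times\cO,\qquad (k,z)\equiv(k^*,z^*)\bmod q_0.
\end{equation}
\item A real point $(k_\infty,z_\infty)$ at which $k$ and all the $\psi_i$ are positive and $\Nm z\ne0$, and an open neighbourhood $V$ of it. We put $m_\infty=\Phi(k_\infty,z_\infty)$.
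\end{itemize}
Fix such a datum. A number $m$ is \emph{attained} if $m=\Phi(k,z)$ for some $(k,z)\in PV$ satisfying \eqref{eq:class} at which all the $\psi_i$ are prime.

For $q$ coprime to $q_0$, let $T_q$ be the group of elements of norm $1$ in $\cO/q\cO$. Then $\#T_q=q\prod_{p\mid q}(1-(\frac Dp)p^{-1})$, and each unit of $\Z/q\Z$ is the norm of exactly $\#T_q$ elements. Let $q_1$ be a fixed power of $q_0$.

\begin{definition}\label{def:family}
An \emph{$H$-family of norm $Q$} in $\cO$ is a finite family $(\zeta_\eps)$ of elements of $\cO$, all of norm $Q>0$, with the following properties.
\begin{enumerate}
\item Every prime factor of $Q$ exceeds $H$, and no $\zeta_\eps$ is divisible by a rational prime.
\item We have $\zeta_\eps\equiv1\bmod q_1$, and both coordinates of $\zeta_\eps/\sqrt Q-1$ are at most $1/H$ in absolute value.
\item If $q\le H$ is coprime to $q_0$ and $\zeta\in\cO/q\cO$ has norm $Q$, then the proportion of $\eps$ with $\zeta_\eps\equiv\zeta\bmod q$ differs from $1/\#T_q$ by at most $H^{-4}$.
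\end{enumerate}
\end{definition}

An $H$-family is also an $H'$-family for $H'\le H$. We use the same definition for the split ring $\cO_1$. The existence of such families is proved in Lemma~\ref{lem:family}.

\begin{theorem}\label{thm:tech}
There are bounded open intervals $I\ni k_\infty$ and $I'\ni m_\infty$ such that the following holds whenever $q_1$ is a sufficiently high power of $q_0$. Let $Q$ be the norm of a $Y$-family in $\cO$, and let $J$ be the norm of a $QY$-family in $\cO_1$. Let $L\ge1$ be coprime to $QJ$ and have no prime factor below $y$. Assume that $QJL$ is small, and let $m_0\in\Z$. Among the pairs $(h,m)$ with $h$ prime and
\begin{equation}\label{eq:pairs}
\begin{gathered}
h\sqrt J\in PI,\qquad h\equiv k^*\bmod q_1,\qquad m\in P^3I',\qquad Jh\mid m,\\
m\equiv m^*\bmod q_1,\qquad m\equiv c\bmod Q,\qquad m\equiv m_0\bmod L,
\end{gathered}
\end{equation}
the number for which $m$ is not attained is $\lesssim y^{-1/4}P^3/(QJL)$, uniformly in $m_0$.
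\end{theorem}

\subsection{Linear forms in primes}
Put
\[
\Lambda_w(n)=\prod_{p<w}\frac{p}{p-1}\mathbf 1_{p\nmid n},\qquad
\lambda_x(n)=\prod_{p<x,\ p\notin S}\frac p{p-1}\mathbf 1_{p\nmid n}.
\]

\begin{theorem}[Leng; OpenAI]\label{thm:gowers}
For each $t\ge2$ there is $c_t>0$ such that, for $X\ge3$ and $w=\exp((\log X)^{1/10})$, the von Mangoldt function satisfies
\[
\|\Lambda-\Lambda_w\|_{U^t[X]}\ll_t\exp(-(\log X)^{c_t}).
\]
\end{theorem}

Leng \cite{Leng}, using the inverse theorem of Leng, Sah and Sawhney \cite{LSS}, proves this bound with $\Lambda_w$ replaced by the Siegel model of Tao and Ter\"av\"ainen \cite{TT}. That model is $\Lambda_w$ itself unless a Dirichlet $L$-function has a real zero within $O(1/\log w)$ of $1$. By \cite{OAI}, no Dirichlet $L$-function vanishes in $\Re s>7/8$, so there is no such zero for large $X$.

\begin{lemma}\label{lem:linear}
Let $\phi_1,\dots,\phi_t$, where $t\ge2$, be integral affine-linear forms in three variables, whose linear parts have small coefficients and are pairwise non-proportional. Let $\cB\subset\Z^3$ be a box with sides $O(P)$, such that $P^3/\#\cB$ is small and $1\le\phi_i\ll P$ on $\cB$. If $f_1=\vartheta-\Lambda_w$ and $f_2,\dots,f_t\in\{\vartheta,\Lambda_w\}$, then $\E_\cB\prod_if_i(\phi_i)\ll1/y$.
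\end{lemma}

\begin{proof}
Restrict the $f_i$ to $[1,X]$, where $X=\lfloor P\cL\rfloor$, and view them as functions on $\F_q$ for a prime $q\in(4X,8X)$. The linear parts remain pairwise non-proportional modulo $q$. The indicator of $\cB$ is a combination of characters of $\F_q^3$, with coefficients of total modulus $O(\cL^3)$. Each character is a function of one linear form. Either it can be absorbed into some $f_i$, which does not change the $U^t$ norm, or that form is proportional to none of the others.

The generalised von Neumann inequality bounds an average over $\F_q^3$ of at most $t+1$ functions of pairwise non-proportional forms by the $U^t$ norm of one function times the sup norms of the others; see \cite{GT,GW}. Hence the average over $\cB$ is
\[
\lesssim\frac{q^3}{\#\cB}\|\vartheta-\Lambda_w\|_{U^t[X]}.
\]
Higher prime powers contribute a negative power of $P$ to this norm. As $q^3/\#\cB$ and $y$ are small, the lemma follows from Theorem~\ref{thm:gowers}.
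\end{proof}

\subsection{Three applications of the sieve}
We use the fundamental lemma \cite[Lemma~6.3]{IK} in the following form. Let $E_p$, for $p<x$, be events in a finite probability space, and suppose that $\Pr(\bigcap_{p\mid d}E_p)=\prod_{p\mid d}g(p)+r_d$ for square-free $d$. Assume that $g(p)\ll1/p$ and $1-g(p)\gg1$. Then, for $s\ge1$,
\begin{equation}\label{eq:FL}
\Pr(\text{no $E_p$ occurs})=(1+O(e^{-s}))\prod_{p<x}(1-g(p))+O\Big(\sum_{d\le x^s}|r_d|\Big).
\end{equation}
Moreover, the indicator of this event has a majorant $\sum_{d\le x^s}\rho_d\prod_{p\mid d}\mathbf 1_{E_p}$, with $|\rho_d|\le1$, whose mean also satisfies \eqref{eq:FL}. We call $x^s$ the level.

Our families are made of random subproducts, following Erd\H os and R\'enyi \cite{ER}.

\begin{lemma}\label{lem:family}
For all large $H$, each of $\cO$ and $\cO_1$ contains an $H$-family whose norm satisfies $\log Q\ll(\log H)^2$.
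\end{lemma}

\begin{proof}
The proof is the same for both rings. Let $W=H^A$ for a large constant $A$. Choose $\beta=u+vX$ uniformly at random subject to
\[
|u-W^2|\le W,\quad |v|\le W,\quad \beta\equiv1\bmod q_1,\quad p\nmid\Nm\beta\ \text{ for all }p\le H.
\]
Let $q\le H$ be coprime to $q_0$, and apply \eqref{eq:FL} with level $W^{1/10}$ in each class of $(\cO/q\cO)^\times$. The main term does not depend on the class. If $A$ is large, it follows that there are $\gg W^2/(\log H)^2$ choices for $\beta$, and that each class has at least half of its uniform probability. The map $\beta\mapsto\bar\beta/\beta$ from $(\cO/q\cO)^\times$ to $T_q$ is surjective, by Hilbert's Theorem 90 at the unramified primes dividing $q$. So $|\E\chi(\bar\beta/\beta)|\le1/2$ for every non-trivial character $\chi$ of $T_q$.

Choose $\beta_1,\dots,\beta_\ell$ independently, where $\ell=\lceil50\log H\rceil$. For $\eps\in\{0,1\}^\ell$ put $\zeta_\eps=\prod_i\beta_i^{1-\eps_i}\bar\beta_i^{\eps_i}$. The Fourier coefficient at $\chi$ of the distribution of $\zeta_\eps/\zeta_{\mathbf 0}$ in $T_q$ is
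\[
\prod_{i\le\ell}\frac{1+\chi(\bar\beta_i/\beta_i)}2,
\]
which has mean square at most $(3/4)^\ell\le H^{-12}$. There are at most $H^3$ pairs $(q,\chi)$. With probability at least $1-1/H$, all these coefficients are therefore at most $H^{-4}$ in modulus. This gives property (3).

The probability that $\beta$ is divisible by a rational prime is $O((\log H)^2/H)$, since such a prime exceeds $H$. The same bound holds for the probability that a given prime $p>H$ divides $\Nm\beta$, and each $\Nm\beta_i$ has $O(1)$ prime factors. So, with probability $1-o(1)$, the norms $\Nm\beta_i$ are pairwise coprime and no $\beta_i$ is divisible by a rational prime. This gives (1). Finally, $\beta_i/\sqrt{\Nm\beta_i}=1+O(1/W)$ gives (2), and $\log Q\ll\ell\log W$.
\end{proof}

The next lemma contains the second moment argument common to our two averages. Let $\cB\subset\Z^s$ be a box with all sides at least $P^{1/2}$, and fix an integer $\kappa\ge1$. For $\eps$ in a finite index set, let $G_\eps$ be an integral polynomial of bounded degree, and let $X_\eps:\cB\to\R$ satisfy $\E_\cB X_\eps^2\lesssim1$. Call $\eps$ \emph{degenerate} if $G_\eps$ is the zero polynomial modulo some prime in $[y,w)$. Call a pair $(\eps,\eps')$ \emph{independent} if
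\begin{enumerate}
\item[(a)] for all but $O(\cL)$ primes $p$, each of $G_\eps$ and $G_{\eps'}$ vanishes on a proportion $\kappa/p+O(p^{-2})$ of $\F_p^s$, and they vanish together on a proportion $O(p^{-2})$;
\item[(b)] $\E_\cB\,(X_\eps-\lambda_w(G_\eps)^\kappa)(X_{\eps'}-\lambda_w(G_{\eps'})^\kappa)\ll1/y$.
\end{enumerate}

\begin{lemma}\label{lem:moment}
Suppose that all but a proportion $O(1/y)$ of the pairs are independent, and let $\sigma$ be the proportion of degenerate indices. Then
\[
\E_\cB\big|\E_\eps\big(X_\eps-\lambda_y(G_\eps)^\kappa\big)\big|\lesssim y^{-1/2}+\sigma.
\]
\end{lemma}

\begin{proof}
The degenerate indices contribute $\lesssim\sigma$. For the others write $X_\eps-\lambda_y(G_\eps)^\kappa=A_\eps+B_\eps$, where $A_\eps=X_\eps-\lambda_w(G_\eps)^\kappa$. Both terms have mean square $\lesssim1$. By Cauchy--Schwarz and (b), it suffices to show that $\E_\cB B_\eps B_{\eps'}\lesssim1/y$ for an independent pair of non-degenerate indices.

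For $x,x'\in\{y,w\}$, formula \eqref{eq:FL} with level $P^{1/10}$ expresses $\E_\cB\lambda_x(G_\eps)^\kappa\lambda_{x'}(G_{\eps'})^\kappa$ as the product of its local means, with an error $O(1/w)$. Indeed, a non-zero polynomial of bounded degree vanishes on a proportion $O(1/p)$ of $\F_p^s$; and if $G_\eps G_{\eps'}$ vanishes on all of $\F_p^s$ for some $p<y$ outside $S$, then both sides are zero. The local means for $p<y$ do not depend on $x,x'$, and their product is $\lesssim1$. By (a), those for $p\ge y$ are $1+O(p^{-2})$, apart from $O(\cL)$ which are $1+O(1/p)$. Their product is $1+O(\cL/y)$. The four terms in $\E_\cB B_\eps B_{\eps'}$ therefore cancel to the required accuracy.
\end{proof}

Fix a closed box $I_0\times V_0\subset V$, with $(k_\infty,z_\infty)$ in its interior, on which $k$ and the $\psi_i$ are positive and $\Nm z\ne0$. For a small $Q\ge1$ put $Z=P/\sqrt Q$. We show that norms without small prime factors are Fourier-uniform among integers without small prime factors.

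\begin{lemma}\label{lem:norms}
There are a fixed power $q_2$ of $q_0$ and a fixed compact interval $I_1$, with $\Nm z_\infty$ in its interior, for which the following holds. Let
\[
\cM=\{M\in\Z\cap Z^2I_1: M\equiv\Nm z^*\bmod q_2\}.
\]
There is a function $f:\cM\to[0,\infty)$ with $f(M)\lesssim\tau(|M|)$ and
\[
\sup_{\theta\in\R}\Big|\sum_{M\in\cM}(f(M)-\lambda_w(M))e(\theta M)\Big|\lesssim\frac{Z^2}{w}.
\]
If $f(M)\ne0$, then $\lambda_w(M)\ne0$ and $M=\Nm z$ for some $z\in\cO\cap ZV_0$ with $z\equiv z^*\bmod q_0$.
\end{lemma}

\begin{proof}
The norm is a submersion wherever it is non-zero. Hence there are an interval $I_1\not\ni0$ and a smooth $\omega\ge0$, supported in $V_0$, such that the image of $\omega(z)\,dz$ under $\Nm$ has density $1$ on $I_1$. For the same reason we may choose $q_2$ so that the image of Haar measure on the $S$-adic class $z\equiv z^*\bmod q_0$ has constant positive density on the class $\Nm z^*\bmod q_2$. We take $q_2$ so large that the $p$-adic valuation is constant on this class for each $p\in S$. Put
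\[
f(M)=\kappa_0\lambda_w(M)\sum_{\substack{z\equiv z^*\bmod q_0\\ \Nm z=M}}\omega(z/Z),
\]
where $\kappa_0\asymp\prod_{p<w,\,p\notin S}(1-(\frac Dp)p^{-1})^{-1}\lesssim1$ is chosen so that the main term of $\sum_{\cM}f(M)$ given by \eqref{eq:FL} is $Z^2|I_1|/q_2$. The number of $z\in ZV_0$ of norm $M$ is $O(\tau(|M|))$. It remains to estimate the exponential sum.

Write $\theta=a/q+\beta$, with $\gcd(a,q)=1$, $q\le Z^{1.9}$ and $|\beta|\le q^{-1}Z^{-1.9}$. Suppose first that $q\le Z^{0.1}$. Cut the range of $z$ into squares of side $Z^{0.8}$, cut the range of $M$ into intervals of length $Z^{1.8}$, and fix residues modulo $qq_2$. On each piece, $\omega$ and the phase are constant up to $O(Z^{-0.1})$. The pieces meeting the boundary form a proportion $O(Z^{-0.2})$. By \eqref{eq:FL}, the sums weighted by $f$ and by $\lambda_w$ both have the form
\[
\frac{Z^2}{q_2}\int_{I_1}e(\beta Z^2t)\,dt\ \prod_{p\mid q}\gamma_p+O(Z^2/w),
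\]
where $\gamma_p$ is the mean of the $p$-component of $e(aM/q)$ under the corresponding $p$-adic distribution of $M$. The two distributions agree for $p<w$: for $p\in S$ by the choice of $q_2$, and otherwise because the norm maps units uniformly onto units. If $p\mid q$ and $p\ge w$, then $|\gamma_p|\le1/p$ for $f$, by the evaluation of Gauss sums, and $\gamma_p=0$ for $\lambda_w$. This settles the first case.

Suppose now that $q>Z^{0.1}$. Replace $\lambda_w$ by its sieve majorant of level $Z^{0.001}$. The difference is non-negative, so \eqref{eq:FL} shows that each sum changes by $O(Z^2/w)$. In the sum over $z=u+vX$, fix $v$, the sieve modulus $d$, and the class of $u$ modulo $dq_2$. By Weyl differencing and partial summation, the remaining sum over $u$ is
\[
\ll\Big(\sum_{|l|\ll Zd^2}\min(Z,\|l\theta\|^{-1})\Big)^{1/2}\ll Z^{0.96}.
\]
The total is $O(Z^{1.97})$. The other sum consists of at most $Z^{0.001}$ geometric progressions, each of size $\lesssim q\le Z^{1.9}$.
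\end{proof}

\subsection{The first average}
Let $(\zeta_\eps)$ be a $Y$-family in $\cO$ of small norm $Q$.

\begin{proposition}\label{prop:first}
Let $R\ge1$ be small, coprime to $Q$ and without prime factors below $y$. Let $k_1,M_1\in\Z$ with $\gcd(M_1,R)=1$. Consider the points $(k,z)\in PI_0\times ZV_0$ which satisfy \eqref{eq:class} and
\[
k\equiv1\bmod Q,\qquad k\equiv k_1\bmod R,\qquad \Nm z\equiv M_1\bmod R,\qquad \lambda_y(\Nm z)\ne0.
\]
The number of these for which $k(ck^2+bQ\Nm z)$ is not attained is $\lesssim y^{-1/2}P^3/(QR)^2$.
\end{proposition}

\begin{proof}
There are $\#T_R\ll R$ classes $z_1\bmod R$ of norm $M_1$. Fix one, and drop the condition $\lambda_y(\Nm z)\ne0$. The points $(k,z)$ are then parametrised by a box $\cB\subset\Z^3$ with $\#\cB\asymp P^3/(Q^2R^3)$. By Definition~\ref{def:family}(2), the point $(k,\zeta_\eps z)$ lies in $PV$ and satisfies \eqref{eq:class}. The functions $\psi_i(k,\zeta_\eps z)$ are integral affine-linear forms on $\cB$. Their linear parts are small, and their values are positive, $O(P)$ and coprime to $q_0$. We apply Lemma~\ref{lem:moment} with $\kappa=r$ and
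\[
G_\eps=\prod_{i\le r}\psi_i(k,\zeta_\eps z),\qquad
X_\eps=\prod_{i\le r}\frac{\varphi(q_0)}{q_0}\vartheta(\psi_i(k,\zeta_\eps z)).
\]

Suppose that the $2r$ forms attached to $\eps$ and $\eps'$ have pairwise non-proportional linear parts. Then (a) holds for all primes not dividing a certain small non-zero integer. Moreover, $\lambda_w(G_\eps)^r$ is obtained from $X_\eps$ on replacing $\vartheta$ by $\Lambda_w$, so (b) follows from Lemma~\ref{lem:linear} by telescoping. If instead two of the linear parts are proportional, then $\mu_i\zeta_\eps=\rho\mu_j\zeta_{\eps'}$ for some $i,j$ and some $\rho\in\Q$. Taking norms gives $\rho^2=\Nm\mu_i/\Nm\mu_j$. So, given $\eps$, there are at most $2r^2$ possible values of $\zeta_{\eps'}$. Each is taken with frequency $O(1/y)$, by Definition~\ref{def:family}(3) for a prime $q\in(y/2,y]$. Thus all but a proportion $O(1/y)$ of the pairs are independent.

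Let $p\ge y$. If $p\nmid R$, then $G_\eps$ is non-zero modulo $p$, since $\mu_i\zeta_\eps\not\equiv0$ and the trace pairing is perfect. If $p\mid R$, then as $z_1$ varies, $\zeta_\eps z_1$ is uniformly distributed on a smooth conic over $\F_p$ with at least $p-1$ points. Each $\psi_i(k_1,\cdot)$ vanishes at no more than two of them. So the average of $\sigma$ over $z_1$ is at most $\sum_{p\mid R}2r/(p-1)\lesssim1/y$. Summing the conclusion of Lemma~\ref{lem:moment} over $z_1$ gives
\begin{equation}\label{eq:first}
\sum_{k,z}\big|\E_\eps X_\eps-\E_\eps\lambda_y(G_\eps)^r\big|\lesssim y^{-1/2}\frac{P^3}{Q^2R^2}.
\end{equation}

Now fix $(k,z)$ with $\lambda_y(\Nm z)\ne0$, and sieve the set of indices $\eps$. Let $q\le Y$ be square-free and composed of primes $p<y$ outside $S$. By Definition~\ref{def:family}(3), the proportion of $\eps$ with $q\mid G_\eps$ is $\prod_{p\mid q}g(p)+O(q^2Y^{-4})$. Here $g(p)$ is the proportion of points of the conic $\Nm z'\equiv Q\Nm z\bmod p$ at which some $\psi_i(k,z')$ vanishes, so that $g(p)\le2r/(p-1)\le1/2$. Formula \eqref{eq:FL} with level $Y$ yields
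\[
\E_\eps\lambda_y(G_\eps)^r\gg(\log y)^{-2r}.
\]
On the other hand, $\Phi(k,\zeta_\eps z)=k(ck^2+bQ\Nm z)$ for every $\eps$. If this number is not attained, then every $X_\eps$ vanishes at $(k,z)$. The proposition now follows from \eqref{eq:first}.
\end{proof}

\subsection{The proof of Theorem~\ref{thm:tech}}
To a member $u+vX$ of the family in $\cO_1$, with index $\eta$, attach $j_\eta=u+v$ and $j'_\eta=u-v$. These are coprime integers with product $J$. Both are $1\bmod q_1$, and both are $(1+o(1))\sqrt J$. Definition~\ref{def:family}(3) says that $j_\eta$ is equidistributed in $(\Z/q\Z)^\times$ for $q\le QY$ coprime to $q_0$. Note also that $\gcd(J,Q)=1$ and $Q\equiv1\bmod q_1$.

\subsubsection{The parametrisation}
Write $m=Jhn$ and put
\[
k=j_\eta h,\qquad G_\eta=\frac{j'_\eta n-ck^2}{bQ},\qquad\text{so that}\qquad m=k(ck^2+bQG_\eta).
\]
Choose intervals $I\ni k_\infty$ and $I''\ni m_\infty/k_\infty$ so short that the conditions
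\begin{equation}\label{eq:box}
h\sqrt J\in PI,\qquad n\sqrt J\in P^2I''
\end{equation}
imply $k\in PI_0$ and $G_\eta\in Z^2I_1$ for large $P$. Shrink $I$ and choose $I'$ so that \eqref{eq:pairs} implies \eqref{eq:box}.

Fix a unit class $h_1\bmod q_1QL$ with $h_1\equiv k^*\bmod q_1$. The congruences for $m$ in \eqref{eq:pairs} then determine a class $n_1\bmod q_1QL$. Taking least non-negative representatives, write
\[
h=h_1+q_1QLv_1,\qquad n=n_1+q_1QLv_2.
\]
Then \eqref{eq:box} defines a box $\cB$ of points $(v_1,v_2)$. As $h_1$ varies, these boxes contain $O(\mathcal N)$ points in all, where $\mathcal N=P^3/(QJL)$, and they cover all the pairs in \eqref{eq:pairs}.

Let $\cH=\{\eta:j_\eta h_1\equiv1\bmod Q\}$. It contains a proportion $(1+o(1))/\varphi(Q)$ of the indices. For $q\le Y$ coprime to $q_0$, each unit class modulo $q$ contains $j_\eta$ for a proportion
\begin{equation}\label{eq:cond}
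1/\varphi(q)+O(Y^{-4})
\end{equation}
of the $\eta\in\cH$. If $\eta\in\cH$, then $k\equiv1$ and $j'_\eta n\equiv m\equiv c$ modulo $Q$, so $G_\eta$ is integral outside $S$. If $q_1$ is a high enough power of $q_0$, then $G_\eta=(m/k-ck^2)/(bQ)$ is $S$-adically as close as we please to $\Nm z^*$. Hence $G_\eta$ takes values in $\cM$ on $\cB$, and
\[
G_\eta=A_\eta v_2+\phi_\eta(v_1),\qquad A_\eta=q_1Lj'_\eta/b.
\]
Here $A_\eta$ is an integer, and $\phi_\eta$ is a quadratic polynomial with small integer coefficients and leading coefficient $-cq_1^2QL^2j_\eta^2/b$.

\subsubsection{The second average}
We apply Lemma~\ref{lem:moment} to the indices $\eta\in\cH$, with $\kappa=1$ and $X_\eta=f(G_\eta)$, where $f$ comes from Lemma~\ref{lem:norms}.

On the support of $f$, the part of $M$ composed of primes in $S$ is bounded, and the remaining part is coprime to $A_\eta$. Applying the standard inequality $\tau(l)^2\ll\sum_{d\mid l,\,d\le l^{1/4}}\tau(d)^{O(1)}$ to the latter part and summing over $v_2$, we obtain
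\begin{equation}\label{eq:L2}
\E_\cB X_\eta^2\lesssim1.
\end{equation}

We claim that $(\eta,\eta')$ is independent whenever $j_\eta\ne j_{\eta'}$. By \eqref{eq:cond}, this covers all but a proportion $O(1/y)$ of the pairs. Write $A,A',\phi,\phi'$ for the quantities attached to $\eta,\eta'$. The polynomial
\[
\varpi(v_1)=A'\phi(v_1)-A\phi'(v_1)=A'G_\eta-AG_{\eta'}
\]
has degree two, since its leading coefficient is a non-zero multiple of $j_\eta^3-j_{\eta'}^3$. Modulo any prime dividing neither this coefficient nor $AA'$, each of $G_\eta,G_{\eta'}$ has exactly $p$ zeros, and they have at most two in common. This proves (a).

For (b), let $\widehat g$ be the Fourier transform of $g=(f-\lambda_w)\mathbf 1_\cM$. Let
\[
K(\theta)=\sum_{v_2}e(\theta v_2),\qquad W(\theta,\theta')=\sum_{v_1}e(\theta\phi(v_1)+\theta'\phi'(v_1)),
\]
the sums running over the sides of $\cB$. Then
\[
\sum_\cB g(G_\eta)g(G_{\eta'})=\iint\widehat g(\theta)\widehat g(\theta')K(A\theta+A'\theta')W(\theta,\theta')\,d\theta\,d\theta'.
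\]
Translate $(\theta,\theta')$ by $(A't,-At)$, which leaves the factor $K$ unchanged, and integrate over $t\in[0,1]$ first. H\"older's inequality bounds the result by $\|K\|_1\|\widehat g\|_2\|\widehat g\|_4E^{1/4}$, where $E$ is the number of solutions of $\varpi(a_1)+\varpi(a_2)=\varpi(a_3)+\varpi(a_4)$ in the range of $v_1$. After completing the square, these give solutions of $u_1^2+u_2^2=u_3^2+u_4^2$ with $|u_i|\le HP$, for some small $H$. So $E\lesssim(HP)^2$. Also $\|K\|_1\ll\cL$, and Lemma~\ref{lem:norms} gives
\[
\|\widehat g\|_2\lesssim P,\qquad\|\widehat g\|_4\le\|\widehat g\|_2^{1/2}\|\widehat g\|_\infty^{1/2}\lesssim P^{3/2}w^{-1/2}.
\]
The sum is therefore $\lesssim H^{1/2}P^3w^{-1/2}$. Since $P^3/\#\cB$ is small, this proves (b).

Let $p\ge y$ with $p\nmid L$. If $p\nmid j'_\eta$, then $p\nmid A_\eta$. If $p\mid j'_\eta$, then $p$ does not divide the leading coefficient of $\phi_\eta$. In either case $G_\eta$ is non-zero modulo $p$. For $p\mid L$, it is zero modulo $p$ only if $c(j_\eta h_1)^3\equiv m_0\bmod p$. For each $\eta$, this holds for at most three classes $h_1\bmod p$. As $\cH$ depends only on $h_1\bmod Q$, the average of $\sigma$ over $h_1$ is $\lesssim1/y$. Summing Lemma~\ref{lem:moment} over $h_1$, we obtain
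\begin{equation}\label{eq:second}
\sum_{h,n}\big|\E_{\eta\in\cH}X_\eta-\E_{\eta\in\cH}\lambda_y(G_\eta)\big|\lesssim y^{-1/2}\mathcal N.
\end{equation}

\subsubsection{Conclusion of the proof}
Let $\mathcal X$ be the set of $(h,n)$ in our boxes for which $h$ is prime and $m=Jhn$ is not attained. Fix such a point. A prime $p<y$ outside $S$ divides $G_\eta$ if and only if $c(j_\eta h)^3\equiv m\bmod p$, which holds for at most three classes of $j_\eta$. By \eqref{eq:cond} and \eqref{eq:FL}, we have $\E_{\eta\in\cH}\lambda_y(G_\eta)\gg(\log y)^{-3}$. Hence \eqref{eq:second}, Cauchy--Schwarz and \eqref{eq:L2} give
\begin{equation}\label{eq:third}
\#\mathcal X\lesssim y^{-1/2}\mathcal N+(\mathcal N\Sigma)^{1/2},\qquad
\Sigma=\sum_{(h,n)\in\mathcal X}\E_{\eta\in\cH}\mathbf 1_{X_\eta\ne0}.
\end{equation}
Since $\cH$ contains a proportion $\gg1/Q$ of the indices,
\[
\Sigma\ll Q\max_\eta\#\{(h,n)\in\mathcal X:\ j_\eta h\equiv1\bmod Q,\ X_\eta\ne0\}.
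\]

Fix $\eta$ and put $R=JL$. For each $(h,n)$ counted here, Lemma~\ref{lem:norms} provides $z\in ZV_0$ with $z\equiv z^*\bmod q_0$, $\Nm z=G_\eta$ and $\lambda_w(\Nm z)\ne0$. In particular $\Nm z$ is coprime to $R$. The point $(k,z)$, where $k=j_\eta h$, determines $(h,n)$, and $k(ck^2+bQ\Nm z)=m$ is not attained. Furthermore,
\[
j_\eta\mid k,\qquad ck^2+bQ\Nm z\equiv0\bmod j'_\eta,\qquad ck^2+bQ\Nm z\equiv m_0k^{-1}\bmod L.
\]
There are at most $j'_\eta L$ possibilities for $k\bmod R$, and for each there are at most $j_\eta$ possibilities for $\Nm z\bmod R$. Applying Proposition~\ref{prop:first} to these at most $R$ pairs of classes gives
\[
\Sigma\lesssim QR\cdot y^{-1/2}\frac{P^3}{(QR)^2}=y^{-1/2}\mathcal N.
\]
By \eqref{eq:third}, $\#\mathcal X\lesssim y^{-1/4}\mathcal N$, as required. \qed

\section{Application to cubic hypersurfaces}\label{sec:application}

Throughout this section, $r$ denotes the larger of $\#\Psi_1$ and $\#\Psi_2$. A point over $\Z_p$ is a \emph{unit point} if all the relevant linear forms are units there.

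\subsection{Planes through the line}
Let $(C,\Psi)$ be one of the two marked cubic forms. After a unimodular change of variables, write $\x=(\bs,\bu)\in\Z^{n-2}\times\Z^2$, the line being $\bs=\mathbf 0$. A primitive $\ba\in\Z^{n-2}$ defines the plane $\Pi_\ba=\{(k\ba,\bu)\}$. On it we have
\[
C(k\ba,\bu)=k\,\mathfrak q_\ba(k,\bu),
\]
where $\mathfrak q_\ba$ is a ternary quadratic form. The binary form $\mathfrak n_\ba(\bu)=\mathfrak q_\ba(0,\bu)$ depends linearly on $\ba$.

\begin{lemma}\label{lem:planes}
There is a non-zero $\Delta\in\Z[\bs]$ with the following property. If $\Delta(\ba)\ne0$, then there are an integer $D\mid\Delta(\ba)$ and an isomorphism $\iota:\Z\times\cO_D\to\Pi_\ba$, defined over $\Z[1/2\Delta(\ba)]$, which brings $C$ and $\Psi$ to the shape \eqref{eq:shape}. The coefficients $b,c,\mu_i$ are units over this ring, and the linear forms remain pairwise non-proportional.
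\end{lemma}

\begin{proof}
A common root of all the $\mathfrak n_\ba$ would be a singular point of $C$ on the line. So this linear system has no base point. Its general member therefore has distinct roots, and does not vanish at any given point of the line. The conics $\mathfrak q_\ba=0$ are the fibres of the projection from the line, whose total space is the blow-up of $C=0$ along the line. As this is smooth, the general conic is smooth.

Take $\Delta$ to be divisible by $\mathfrak n_\ba(1,0)$, by the discriminants of $\mathfrak n_\ba$ and $\mathfrak q_\ba$, and by $\mathfrak n_\ba(\gamma_2,-\gamma_1)$ for each $\psi\in\Psi$, where $\psi(\mathbf 0,\bu)=\gamma_1u_1+\gamma_2u_2$. Let $D$ be the discriminant of $\mathfrak n_\ba$. Completing the square gives $\mathfrak q_\ba=ck^2+b\Nm z$ with $b,c$ units, and $\Nm\mu_i$ is a unit multiple of the corresponding value $\mathfrak n_\ba(\gamma_2,-\gamma_1)$.

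Finally, if distinct $\psi,\psi'\in\Psi$ satisfy $\psi'=\rho\psi$ on $\Pi_\ba$, then $\rho$ is determined by the restriction to the line, and $\psi'-\rho\psi$ is a non-zero linear form in $\bs$ vanishing at $\ba$. We include integral multiples of these finitely many linear forms as factors of $\Delta$.
\end{proof}

Call $\Pi_\ba$ \emph{regular} if $\Delta(\ba)\ne0$. A prime $p$ is \emph{good} for it if $p>4r+7$ and $p\nmid\Delta(\ba)$, and \emph{bad} otherwise.

\begin{lemma}\label{lem:good}
If $p$ is good for a regular plane, then every $m\in\Z_p$ is the value of $C$ at a unit point of the plane.
\end{lemma}

\begin{proof}
Choose a unit $k$ with $ck^3\not\equiv m\bmod p$. The conic $b\Nm z=m/k-ck^2$ is smooth modulo $p$ and has at least $p-1$ points. The linear forms vanish at no more than $2r$ of them. Lift one of the others by Hensel's lemma.
\end{proof}

\begin{lemma}\label{lem:approx}
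For $v$ in a finite set of places, let $\x_v\in\Q_v^n$ satisfy $C(\x_v)\ne0$, and let a neighbourhood of $\x_v$ be given. There is a regular plane containing, for each $v$, a point of this neighbourhood at which $C$ has the value $C(\x_v)$.
\end{lemma}

\begin{proof}
The points $\x_v$ do not lie on the line. Weak approximation in $\mathbb P^{n-3}$ gives a regular plane with points $\x'_v$ as close to the $\x_v$ as we wish. Multiply $\x'_v$ by the cube root of $C(\x_v)/C(\x'_v)$ which is close to $1$.
\end{proof}

\subsection{Choice of the local points}
Let $\Omega_p\subset\Z_p^{n_1+n_2}$ be the set of unit points, and let $\mathcal A=\prod_pF(\Omega_p)\subset\widehat\Z$. This is a compact set, and the admissible integers are those lying in it.

\begin{proposition}\label{prop:local}
Let $\nu=(\nu_p)\in\mathcal A$, and let $U,\xi$ be as in Theorem~\ref{thm:main}. For $i=1,2$ there are a regular plane for $C_i$ and a parametrisation $\iota_i$ of it, such that $C_i\circ\iota_i$ and the forms $\psi\circ\iota_i$, $\psi\in\Psi_i$, belong to a conic datum. The two data have the same $S$ and $q_0$, and
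\[
m_1^*+m_2^*=(\nu_p)_{p\in S},\qquad m_{1,\infty}+m_{2,\infty}=\xi,\qquad m_{1,\infty}m_{2,\infty}\ne0.
\]
Moreover, $\iota_1(V_1)\times\iota_2(V_2)\subset U$, and $\iota_i$ takes the points satisfying \eqref{eq:class} to integral points.
\end{proposition}

\begin{proof}
By a \emph{solution at $p$} we mean a unit point $(\x_1,\x_2)$ with $F=\nu_p$ and $C_1(\x_1)C_2(\x_2)\ne0$. A \emph{solution at $\infty$} is a point of $U$ with $F=\xi$ and $C_1(\x_1)C_2(\x_2)\ne0$. Solutions exist at every place. Indeed, both components of a unit point or a positive point are non-zero, and $C_i$ is an open map away from the origin. So the two values can be perturbed by opposite amounts.

Fix an auxiliary regular plane for each $C_i$, and let $S_0$ be the set of primes which are bad for either. If $p\notin S_0$, then no member of $\Psi_i$ vanishes identically on the line modulo $p$. Hence every plane through the line has a non-empty open set of unit points. On a regular plane $C_i$ is non-constant, so one of these points has $C_i\notin\{0,\nu_p\}$.

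By Lemma~\ref{lem:approx}, there is a regular plane $\Pi_1$ such that each place in $S_0\cup\{\infty\}$ has a solution with $\x_1\in\Pi_1$. Let $S_1$ consist of $S_0$ and the bad primes of $\Pi_1$. For $p\in S_1\setminus S_0$, choose a unit point $\x_1\in\Pi_1$ with $C_1(\x_1)\notin\{0,\nu_p\}$. Complete it to a solution by applying Lemma~\ref{lem:good} to the auxiliary plane for $C_2$.

A second application of Lemma~\ref{lem:approx} gives a regular plane $\Pi_2$ such that each place in $S_1\cup\{\infty\}$ has a solution in $\Pi_1\times\Pi_2$. Let $S$ consist of $S_1$ and the bad primes of $\Pi_2$. For $p\in S\setminus S_1$, choose a unit point $\x_2\in\Pi_2$ with $C_2(\x_2)\notin\{0,\nu_p\}$, and complete it by applying Lemma~\ref{lem:good} to $\Pi_1$.

We now have a solution in $\Pi_1\times\Pi_2$ at each place of $S\cup\{\infty\}$. In the coordinates of Lemma~\ref{lem:planes}, each component has $k\ne0$. By perturbing it within its plane and rescaling, as in Lemma~\ref{lem:approx}, we may also assume that $\Nm z\ne0$. Multiply the coordinates $k$ and $z$ by rational numbers which are units outside $S$, so that $k_\infty>0$, and so that $k_p$ is a unit and $z_p$ is integral for $p\in S$. This preserves the shape \eqref{eq:shape}. It remains to take $q_0$ sufficiently divisible and the neighbourhoods $V_i$ sufficiently small.
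\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Let $\nu\in\mathcal A$ and take the two data of Proposition~\ref{prop:local}. Choose $q_1$ and intervals $I_i,I'_i$ so that Theorem~\ref{thm:tech} applies to both data. We may assume that the closures of these intervals do not contain $0$. By the compactness of $\mathcal A$, it suffices to prove the theorem for $N\equiv\nu\bmod q_1$.

By Lemma~\ref{lem:family}, we may choose successively
\begin{itemize}
\item a $Y$-family, of norm $Q_1$, in the ring of the first datum;
\item a $Q_1Y$-family, of norm $J_1$, in the split ring;
\item a $Q_1J_1Y$-family, of norm $Q_2$, in the ring of the second datum;
\item a $Q_1J_1Q_2Y$-family, of norm $J_2$, in the split ring.
\end{itemize}
The four norms are pairwise coprime, and their product $\mathcal Q$ is small. We apply Theorem~\ref{thm:tech} to the first datum with $L=Q_2J_2$, where $m_0\equiv N-c_2\bmod Q_2$ and $m_0\equiv N\bmod J_2$. We apply it to the second datum symmetrically.

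Consider the quadruples $(h_1,m_1,h_2,m_2)$, with $h_1,h_2$ distinct primes and $m_1+m_2=N$, in which each pair $(h_i,m_i)$ satisfies \eqref{eq:pairs}. The prime number theorem modulo $q_1$ gives $\gg P^2/(\sqrt{J_1J_2}\,\cL^2)$ choices for $(h_1,h_2)$. The congruences modulo $q_1$ are compatible, as $N\equiv m_1^*+m_2^*$. So for each choice, the conditions say that $m_1$ lies in one class modulo $q_1\mathcal Qh_1h_2$ and in the interval $P^3I'_1\cap(N-P^3I'_2)$. This interval has length $\gg P^3$ if $\delta$ is small enough. Hence the number of quadruples is
\[
\gg\frac{P^2}{\sqrt{J_1J_2}\,\cL^2}\cdot\frac{P\sqrt{J_1J_2}}{\mathcal Q}=\frac{P^3}{\mathcal Q\cL^2}.
\]

We have $0<|m_i|\ll P^3$ and $h_i\ge P^{9/10}$. So either pair $(h_i,m_i)$ belongs to at most three quadruples. By Theorem~\ref{thm:tech}, the number of quadruples in which $m_1$ or $m_2$ is not attained is $\lesssim y^{-1/4}P^3/\mathcal Q$. For large $P$ there is therefore a quadruple in which both are attained. The images under $\iota_1,\iota_2$ of the corresponding points form a prime point in $PU$ with $F=N$. \qed

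\subsection{Proof of Corollary~\ref{cor:main}}
For (1), take $\xi=1$ and $P=N^{1/3}$, with $U$ the set of all positive points.

For (2), let $G$ be a polynomial which is not divisible by $F-N$. After subtracting a multiple of $F-N$, we may assume that its leading form $G^*$ is not divisible by $F$. The form $F$ is absolutely irreducible and the given positive zero is a smooth point. So the nearby real zeros are Zariski dense in $F=0$, and one of them has a bounded neighbourhood $U$ of positive points on which $|G^*|$ is bounded away from zero. For large $P$, the polynomial $G$ has no zero in $PU$. Theorem~\ref{thm:main} with $\xi=0$ gives a prime point of $F=N$ in $PU$, at which $G\ne0$. \qed

\section{Examples}\label{sec:examples}

\begin{example}
Let $C=\ell_1\mathfrak q_1+\ell_2\mathfrak q_2$ be a non-singular integral cubic form in four variables, where the $\ell_i$ are linear, the $\mathfrak q_i$ are quadratic, and no coordinate lies in the span of $\ell_1,\ell_2$. One such form is the Clebsch cubic
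\[
x_1^3+x_2^3+x_3^3+x_4^3-(x_1+x_2+x_3+x_4)^3,
\]
with $\ell_1=x_1+x_2$ and $\ell_2=x_3+x_4$. The point $(1,\dots,1)$ satisfies all the local conditions for the equation $C(\x_1)=C(\x_2)$. By Theorem~\ref{thm:special}, the points with prime coordinates are Zariski dense in this hypersurface.
\end{example}

\begin{example}
To illustrate the use of further hyperplanes, fix $t\ge1$ and let $W$ be the product of the primes up to $2t+9$. Take $C_1=C_2=x_1^3+x_2^3+x_3^3+x_4^3$, with the line $x_1+x_2=x_3+x_4=0$. In each block take the four coordinates together with the forms $x_1+jWx_3$ for $1\le j\le t$.

Every even $N$ is admissible. For $p\mid W$ we only need $N$ to be a sum of eight cubes of units. This is clear for $p=2$, follows for $p=3$ because the unit cubes are $\pm1+9\Z_3$, and follows for $p\ge5$ from the Cauchy--Davenport theorem and Hensel's lemma. For $p\nmid W$, the proof of Lemma~\ref{lem:good} applies to the plane $(k+u,k-u,k+v,k-v)$, on which $C_i=k(4k^2+6(u^2+v^2))$.

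Hence every large even integer can be written as $p_1^3+\dots+p_8^3$ with all the $p_i$ prime, in such a way that $p_1+jWp_3$ and $p_5+jWp_7$ are also prime for $1\le j\le t$.
\end{example}

\end{document}
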